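\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\de}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bm}{\mathbf m}

\title{Prescription of the small eigenvalues of hyperbolic surfaces,
with multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\small
\textsc{Résumé.---}
Toute suite finie, croissante au sens large, de l'intervalle $]0,\frac14[$
est le début du spectre non nul d'une métrique de courbure $-1$ sur chaque
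surface fermée de genre assez grand. Les multiplicités sont arbitraires et
la constante $\frac14$ est optimale.

\medskip
\textsc{Abstract.---}
Every finite nondecreasing sequence in $(0,\frac14)$ is exactly the beginning
of the nonzero spectrum of a metric of curvature $-1$ on each closed surface
of large enough genus. The multiplicities are arbitrary, the next eigenvalue
can be made larger than any given number below $\frac14$, and the constant
$\frac14$ is optimal.

Keywords: hyperbolic surfaces, small eigenvalues, multiplicity of
eigenvalues, inverse spectral problem.
}

\section{Introduction}

The topology of a closed surface limits the multiplicities of the eigenvalues
of its Laplacian (S.~Y.~Cheng \cite{ch76}, G.~Besson \cite{be80}).
Y.~Colin de Verdière discovered that a finite part of the spectrum is
otherwise very flexible. Any finite sequence of positive numbers, repetitions
included, begins the nonzero spectrum of some metric, on every closed manifold
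of dimension at least~3 and on surfaces of large genus (\cite{cdv86},
\cite{cdv87}). J.~Lohkamp added conditions on the volume and the curvature
\cite{lo96}. Simple eigenvalues were prescribed by P.~Guérini for the Hodge
Laplacian \cite{gu04} and by M.~Dahl for the Dirac operator \cite{da05}.
P.~Jammes then prescribed multiple eigenvalues on differential forms, away
from the middle degree \cite{ja11}.

These constructions draw on an infinite-dimensional supply of metrics. Much
less is known for surfaces of curvature $-1$, which have finitely many moduli
and cannot be rescaled. The eigenvalues below $\frac14$, the bottom of the
spectrum of the hyperbolic plane $\HH$, are called \emph{small}. For fixed
$k$, the $k$-th eigenvalue is at most $\frac14+o(1)$ as the genus grows
(\cite{hu74}, \cite{ch75}), so in large genus the inverse problem is about the
small eigenvalues. Two kinds of results are available.

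Near $0$, one can pinch closed geodesics and compare the surface with a graph.
This is how Colin de Verdière realises the sequence $\eps a_1,\dots,\eps a_N$
when $\eps$ is small enough in terms of the $a_k$ \cite{cdv87}, and how
B.~Colbois and he obtain a first eigenvalue of large multiplicity
\cite{cc88}. The method gives no access to eigenvalues of a given size.
Approximate prescription in constant negative curvature is studied in
\cite{mu26}, and \cite{fgpp23} gives symmetric surfaces of low genus with
unexpectedly large multiplicity.

Near $\frac14$, W.~Hide and M.~Magee constructed closed surfaces of growing
genus whose first eigenvalue tends to $\frac14$ \cite{hm23}. Magee, D.~Puder
and R.~van Handel showed that random coverings have an almost optimal gap of
new eigenvalues \cite{mpvh25}. The first eigenvalues of arithmetic surfaces are
dense in $[0,\frac14]$ (\cite{ma24}, \cite{hp24}); see the survey \cite{pe26}.
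For regular graphs, the limit points of the top eigenvalues are described in
\cite{aw23} and \cite{dm24}. These results concern one eigenvalue, or are
approximate, and they do not produce prescribed multiplicities.

We prove here that Colin de Verdière's theorem holds in curvature $-1$ on the
whole interval $(0,\frac14)$. The spectrum of a closed connected surface is
written
\begin{equation}
0=\lambda_0(X,g)<\lambda_1(X,g)\leq\lambda_2(X,g)\leq\ldots
\end{equation}

\begin{theo}\label{intro:th}
Let $N\geq1$ and $0<a_1\leq a_2\leq\ldots\leq a_N<\Lambda<\frac14$. Every
closed connected surface $X$, orientable or not, whose Euler characteristic is
sufficiently negative carries a metric $g$ such that
\begin{itemize}
\item the curvature of $g$ is $-1$;
\item $\lambda_k(X,g)=a_k$ for $1\leq k\leq N$;
\item $\lambda_{N+1}(X,g)>\Lambda$.
\end{itemize}
\end{theo}

\begin{remark}
On an oriented surface, the nonzero spectra of exact $1$-forms, coexact
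$1$-forms and $2$-forms all coincide with that of functions. The theorem thus
prescribes the beginning of the Hodge spectrum in every degree.
\end{remark}

The interval cannot be enlarged, and the surfaces need not contain short
geodesics:

\begin{cor}\label{intro:cor}
Among closed orientable hyperbolic surfaces:
\begin{enumerate}
\item the limit points of $(\lambda_1,\dots,\lambda_N)$ as the genus tends to
infinity are exactly the points with $0\leq a_1\leq\ldots\leq a_N\leq\frac14$;
\item every $a<\frac14$, $a>0$, occurs as $\lambda_1$ with every multiplicity,
whereas each $a>\frac14$ occurs as $\lambda_1$ only with bounded multiplicity;
\item the spectra of Theorem~\ref{intro:th} occur on surfaces of arbitrarily
large injectivity radius.
\end{enumerate}
\end{cor}

The eigenvalues are added one at a time. A hyperbolic torus with one funnel
has at most one small eigenvalue, which can be given any value $b$. We remove a
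large disc from a covering of the surface already built, and put a truncated
torus in its place. This solves the problem approximately. It is close in
spirit to the grafting of small graphs onto expanders in \cite{aw23} and
\cite{dm24}, and to the addition of handles in \cite{bbd88}.

The difficulty is exactness. If $b$ is already an eigenvalue, with
eigenfunctions $\phi_i$, the new eigenfunction interacts with the $\phi_i$ and
the eigenvalue splits. We cancel the interaction by choosing the \emph{shape}
of the disc. We bound it by a distant level curve of the Green potential of a
nonnegative function $\nu$. Whatever $\nu$ is, this curve is almost a
horocycle, so the torus still fits. The interaction turns out to be
proportional to the integrals $\int\nu\phi_i$. Because the $\phi_i$ have mean
zero, these integrals fill a neighbourhood of the origin as $\nu$ varies. We
conclude with the stability argument of Arnol'd and Colin de Verdière
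\cite{cdv88}, which is also the last step in \cite{ja11}.

Our proof does not reach the endpoint $\frac14$, and we obtain no explicit
bound on the genus.

\begin{question}
Does Theorem~\ref{intro:th} hold with $\Lambda=\frac14$? For the empty sequence
this asks for closed surfaces of large genus without small eigenvalues.
\end{question}

\begin{question}
What is the least genus in which a given $a\in(0,\frac14)$ is a first
eigenvalue of multiplicity $N$?
\end{question}

Section~\ref{conv} recalls the facts we need on coverings and funnels, then
describes the surgery and its effect on the spectrum. Theorem~\ref{intro:th}
and its corollary are proved in Section~\ref{presc}.

\section{Convergence of the spectrum when a disc is replaced by a handle}
\label{conv}

Hyperbolic metrics are complete, the Laplacian $\Delta$ is nonnegative, and
continuity of a family of metrics or functions refers to the $C^\infty$
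topology.

Fix $\Lambda\in(0,\frac14)$ and distinct numbers
$b_1,\dots,b_r\in(0,\Lambda)$, listed in any order. Choose $\sigma>0$ so that
the intervals $[b_j-3\sigma,b_j+3\sigma]$ are disjoint and contained in
$(0,\Lambda)$, and put $I_j=(b_j-\sigma,b_j+\sigma)$.

Let $\bm=(m_1,\dots,m_r)\in\N^r$, where zero entries are allowed, and let
$|\bm|=\sum m_j$. A closed connected hyperbolic surface has \emph{type $\bm$}
if it has exactly $m_j$ eigenvalues in each $I_j$ and no other eigenvalue in
$(0,\Lambda]$. We then write $E_j$ for the sum of the eigenspaces belonging to
$I_j$ and $P_j$ for the orthogonal projection onto it. The rest of the spectrum
is at distance at least $2\sigma$ from $I_j$, so
\begin{equation}\label{conv:gap}
\|(1-P_j)f\|\leq\frac1{2\sigma}\|(\Delta-\mu)f\|\qquad(\mu\in I_j).
\end{equation}
Norms without a subscript are $L^2$ norms.

Throughout this section we are given a closed connected orientable surface $Z$
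and a continuous family $(g_\theta)_{\theta\in B}$ of hyperbolic metrics of
type $\bm$ on $Z$, where $B$ is homeomorphic to a closed ball. By compactness
there is $\Lambda'\in(\Lambda,\frac14)$ with
$\lambda_{|\bm|+1}(Z,g_\theta)>\Lambda'$ for all $\theta$. The spaces $E_j$
form vector bundles over $B$, so they have orthonormal bases
$\phi_{j,1},\dots,\phi_{j,m_j}$ depending continuously on $\theta$. These
functions are uniformly bounded in every $C^p$ norm. Let $S_j(\theta)$ be the
matrix of $\Delta-b_j$ in this basis. Its operator norm is at most a constant
$\sigma'\in[\frac\sigma2,\sigma)$.

\subsection{Coverings without new small eigenvalues}

A function on a finite covering of $Z$ is \emph{new} if its sum over every
fibre is zero. For any metric on $Z$, the new functions form the orthogonal
complement of the lifted ones. The spectrum of the covering is the union of the
spectrum of $Z$ and the spectrum on new functions.

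\begin{theo}[\cite{mpvh25}, \cite{mp23}]\label{conv:random}
Fix a hyperbolic metric on $Z$, and let $\alpha_n$ be uniformly distributed
among the homomorphisms from $\pi_1(Z)$ to the symmetric group on $n$ letters.
\begin{itemize}
\item[(a)] For every $\Lambda''<\frac14$, the probability that the covering
defined by $\alpha_n$ has a new eigenvalue in $[0,\Lambda'']$ tends to $0$.
\item[(b)] For every $\gamma\neq1$ in $\pi_1(Z)$, the expected number of fixed
points of $\alpha_n(\gamma)$ is bounded.
\end{itemize}
\end{theo}

\begin{lem}\label{conv:cover}
Fix $o\in Z$ and $k\in\N$. For every large $n$ there are a connected covering
$Z_n\to Z$ of degree $n$ and points $o_0,\dots,o_k\in Z_n$ above $o$ such that,
for all $\theta\in B$,
\begin{itemize}
\item the new eigenvalues of $(Z_n,g_\theta)$ exceed $\Lambda'$;
\item the balls of radius $R_n$ about the $o_i$ are disjoint and isometric to
balls of $\HH$, where $R_n\to\infty$.
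\end{itemize}
\end{lem}

\begin{proof}
If two metrics on $Z$ are bi-Lipschitz close, the Rayleigh quotients of their
lifts are close in ratio, uniformly over all coverings. The space of new
functions is the same for both. Hence the first property follows from~(a),
applied with some $\Lambda''>\Lambda'$ to finitely many values of $\theta$. It
holds with probability tending to $1$, and it implies that $Z_n$ is connected.

The metrics $g_\theta$ are uniformly equivalent, so for the second property it
is enough to consider one of them. Fix $R$. A point above $o$ is the centre of
an embedded ball of radius $R$ unless its label is fixed by one of finitely
many permutations $\alpha_n(\gamma)$, $\gamma\ne1$. By~(b) and Markov's
inequality, at least $n/2$ points above $o$ are such centres, with probability
tending to~$1$. The number of points above $o$ within distance $2R$ of a given
one is bounded independently of $n$. We can therefore choose $k+1$ disjoint
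balls. Finally we let $R$ tend to infinity slowly enough.
\end{proof}

In particular $(Z_n,g_\theta)$ has type $\bm$. We use the same symbol for a
function on $Z$ and for its lifts.

\subsection{Coordinates adapted to an eigenfunction}

We consider ends of the form $(0,x_0]\times\R/\Z$ with a metric
\[
x^{-2}\big(\de x^2+q(x)^2\de\vartheta^2\big),
\]
where $q$ is smooth and positive on $[0,x_0]$. The end of $\HH$ has this form,
with $-\log x$ the distance to the origin and $q=\pi(1-x^2)$. So does a funnel
bounded by a geodesic of length $\ell$, with $-\log x$ the distance to the
geodesic and $q=\frac\ell2(1+x^2)$.

A function $F$ on such an end has \emph{order} $s>0$ if $f=x^{-s}F$ extends to
a smooth positive function on $[0,x_0]\times\R/\Z$. It is \emph{normalised} if
$\int_0^1q(0)f(0,\vartheta)^{1/s}\de\vartheta=1$. Exactly one positive multiple
of $F$ is normalised.

\begin{lem}\label{conv:coord}
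Let $F$ be normalised of order $s$. A neighbourhood of infinity has coordinates
$(y,t)\in(0,y_0]\times\R/\Z$ in which $F=y^s$ and the metric is
\begin{equation}\label{conv:normal}
y^{-2}\big(\de y^2+\de t^2+y\,h\big),
\end{equation}
where the tensor $h$ is smooth up to $y=0$. If $q$, $s$ and $f$ depend
continuously on a parameter in a compact set, so do the coordinates and $h$,
and $y_0$ can be taken constant.
\end{lem}

\begin{proof}
Put $y=xf^{1/s}$ and $t=\int_0^\vartheta q(0)f(0,v)^{1/s}\de v$. Along $x=0$ we
have $\de y=f^{1/s}\de x$ and $\de t=qf^{1/s}\de\vartheta$. So $(y,t)$ are
coordinates near this circle. The metric multiplied by $y^2$ is the smooth
tensor $f^{2/s}(\de x^2+q^2\de\vartheta^2)$, which equals $\de y^2+\de t^2$
along the circle.
\end{proof}

For $\delta<y_0$, the notation $\{y\geq\delta\}$ will mean the compact
complement of the part $\{y<\delta\}$ of the end, and likewise for
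$\{y>\delta\}$. We shall apply the lemma to the functions given by the next two
statements.

\begin{lem}\label{conv:green}
Let $\lambda=s(1-s)$ with $\frac12<s<1$, and let $\nu\geq0$ be a nonzero smooth
function with compact support in $\HH$. Then $\Psi=(\Delta-\lambda)^{-1}\nu$
has order $s$. The function $x^{-s}\Psi$ depends continuously on $s$ and $\nu$,
as long as the support of $\nu$ stays in a fixed compact set.
\end{lem}

\begin{proof}
The kernel of the resolvent is $\frac1{2\pi}Q_{s-1}(\cosh d(z,z'))$, where
$Q_{s-1}$ is the Legendre function (see \cite{bo16}). The product
$v^sQ_{s-1}(v)$ is smooth and positive as a function of $(s,1/v)$ near $1/v=0$.
For $z'$ in a compact set, the law of cosines shows that
$x(z)\cosh d(z,z')$ is smooth and positive up to $x=0$. It remains to integrate
against $\nu$.
\end{proof}

Consider two translations of $\HH$ of the same length $\tau$ along
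perpendicular axes, with $\sinh^2\frac\tau2=\cosh\frac\ell4$ and $\ell>0$. The
quotient $T_\ell$ of $\HH$ by the group they generate is a torus with one
funnel, bounded by a geodesic of length $\ell$. Let $\lambda(\ell)$ be the
bottom of its spectrum.

\begin{lem}\label{conv:torus}
The function $\lambda(\ell)$ is continuous, tends to $0$ as $\ell\to0$, and
equals $\frac14$ for large $\ell$. When $\lambda(\ell)=s(1-s)$ with
$s>\frac12$, it is a simple eigenvalue and the rest of the spectrum lies in
$[\frac14,\infty)$. Its positive eigenfunction $\psi$ has order $s$, and once
$\psi$ is normalised, $\psi$ and $x^{-s}\psi$ depend continuously on $\ell$.
\end{lem}

\begin{proof}
We use three known facts about a non-elementary convex cocompact hyperbolic
surface $T$ of infinite area.
\begin{itemize}
\item Its essential spectrum is $[\frac14,\infty)$ (see \cite{bo16}).
\item It has at most $-\chi(T)$ eigenvalues in $[0,\frac14]$, counted with
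multiplicity \cite{bmm17}.
\item Let $\delta$ be the exponent of convergence of its group. The bottom of
the spectrum is $\frac14$ if $\delta\leq\frac12$. Otherwise it is
$\delta(1-\delta)$, and the lift of the positive eigenfunction is the integral
of the $\delta$-th power of the Poisson kernel against a finite positive
measure on the limit set (\cite{pa76}, \cite{su87}).
\end{itemize}
Since $\chi(T_\ell)=-1$, the first two facts give the assertion on the rest of
the spectrum.

The $T_\ell$ can be realised as a continuous family of metrics on one surface,
in the above form on the funnel. Nearby metrics are then bi-Lipschitz close.
Hence $\lambda(\ell)$ is continuous, and so is the eigenfunction of unit norm,
in $H^1$ and therefore locally in $C^\infty$. The convex core has area $2\pi$.
A test function equal to $1$ on it, and decreasing to $0$ over a distance $1$
in the funnel, gives $\lambda(\ell)=O(\ell)$ as $\ell\to0$. For large $\tau$, a
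reduced word of length $p$ moves the intersection of the axes by at least
$p(\tau-C)$, with $C$ an absolute constant. Thus
$\delta\leq\log3/(\tau-C)$, and $\lambda(\ell)=\frac14$ for large $\ell$.

Finally, lift the funnel to the quadrant $\operatorname{Re}z>0$ of the upper
half-plane. The limit set then lies in $[-\infty,0]$, and
\[
\psi(z)=\int\Big(\frac{(1+\xi^2)\operatorname{Im}z}{|z-\xi|^2}\Big)^s
\de\mu(\xi),\qquad \operatorname{Im}z=\frac{2x|z|}{1+x^2},
\]
where $\mu$ has mass $\psi(i)$. On the fundamental region
$1\leq|z|\leq e^\ell$, $x\leq\frac12$, the point $z$ stays away from
$[-\infty,0]$. So $x^{-s}\psi$ is smooth and positive up to $x=0$, with $C^p$
bounds that are locally uniform in $\ell$. Its continuity in $\ell$ up to $x=0$
follows from Ascoli's theorem. The normalising factor is therefore continuous
as well.
\end{proof}

\subsection{Spectral convergence}\label{conv:sec}

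We now add an eigenvalue in $I_1$. Write $m=m_1$ and $\phi_i=\phi_{1,i}$.

\medskip\noindent\emph{The parameters.}
By Lemma~\ref{conv:torus} there is an interval $J=[\ell_-,\ell_+]$ with
\begin{equation}\label{conv:J}
\lambda(\ell_\pm)=b_1\pm\tfrac\sigma2,\qquad
|\lambda(\ell)-b_1|\leq\tfrac\sigma2\quad\text{for }\ell\in J.
\end{equation}
Let $D\subset\R^m$ be a closed ball about $0$, so small that
$|\sum u_i\phi_i|\leq\frac12$ on $Z$ for all $u\in D$ and $\theta\in B$. The
new parameter is
\[
\omega=(\theta,\ell,u)\in B'=B\times J\times D.
\]
We write $\lambda=\lambda(\ell)=s(1-s)$. The number $s-\frac12$ is bounded
below by a positive constant. Let $\psi$ be the normalised eigenfunction
of~$T_\ell$.

Using the point $o$ and a fixed tangent direction there, identify the universal
covering of $(Z,g_\theta)$ with $\HH$. The same direction identifies the balls
of Lemma~\ref{conv:cover} with balls about the origin of $\HH$. On the
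universal covering, fix a smooth compactly supported function $\zeta\geq0$
whose translates by $\pi_1(Z)$ have sum $1$. Put
\[
\nu=c\,\zeta\,\Big(1+\sum_{i=1}^m u_i\phi_i\Big)\geq0,
\qquad \Psi=(\Delta-\lambda)^{-1}\nu ,
\]
where the constant $c=c(\omega)>0$ is chosen so that $\Psi$ is normalised. It
is continuous on $B'$, hence bounded above and away from $0$. The $\phi_i$ are
orthonormal and have mean zero on $Z$, so unfolding gives
\begin{equation}\label{conv:moment}
\int_\HH\nu\,\phi_i=c\,u_i .
\end{equation}

To adjust the topology, we also fix an integer $k\geq0$ and a surface $Y$ with
one funnel and with spectrum in $[\frac14,\infty)$. We take for $Y$ either
$T_\ell$ with a fixed large $\ell$, or the Möbius band obtained as the quotient
of $\HH$ by a glide reflection.

\medskip\noindent\emph{The surgery.}
Apply Lemma~\ref{conv:coord} to $\psi$ on $T_\ell$, and to $\Psi$ on the copy
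of $\HH$ centred at $o_0$. On $k$ copies of $Y$, and on the copies of $\HH$
centred at $o_1,\dots,o_k$, apply it to the normalised multiple of $x$. Let
$\eps>0$ be small, and let $n$ be so large that the $k+1$ discs
$\{y\geq\eps/2\}$ lie in the balls of Lemma~\ref{conv:cover}. Define
\begin{itemize}
\item $U$, the complement in $Z_n$ of the $k+1$ discs $\{y\geq\sqrt\eps\}$,
with its hyperbolic metric $g_U$;
\item $V$, the disjoint union of the regions $\{y>\eps\}$ of $T_\ell$ and of
the $k$ copies of $Y$, with its hyperbolic metric $g_V$.
\end{itemize}
Glue $U$ to $V$ by identifying the points with the same coordinates $(y,t)$ in
the annuli $\{\eps<y<\sqrt\eps\}$. The result is a closed surface $X$, the
connected sum of $Z_n$, a torus, and $k$ tori or $k$ projective planes. On the
annulus belonging to $o_0$ we have
\begin{equation}\label{conv:match}
\psi=y^s=\Psi .
\end{equation}

Fix a smooth function $\eta_0$ with values in $[0,1]$, equal to $1$ on
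$(-\infty,2]$ and to $0$ on $[3,\infty)$. Let $\eta=\eta_0(y/\eps)$ on the
annuli, extended by $1$ to the rest of $U$ and by $0$ to the rest of $V$. Put
\[
g'=\eta g_U+(1-\eta)g_V ,
\]
and let $g=e^{2w}g'$ be the hyperbolic metric conformal to $g'$.

The discs and annuli above are embedded in fixed manifolds by maps that depend
continuously on $\omega$. As $B'$ is contractible, isotopy extension identifies
all the surfaces $X$ with a single one, in such a way that $g'$ is continuous
in $\omega$. Then $g$ is continuous too, by the implicit function theorem
applied to equation~\eqref{conv:liouville} below.

In what follows, $O(\cdot)$ has a constant independent of $\omega$, $\eps$ and
$n$, and the estimates are asserted for $\eps$ small and $n\geq n_0(\eps)$. In
particular, a quantity that tends to $0$ uniformly in $\omega$, as $n\to\infty$
with $\eps$ fixed, is $O(\eps^2)$.

\begin{theo}\label{conv:th}
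For $\eps$ small and $n\geq n_0(\eps)$, the surface $(X,g)$ has type
$(m_1+1,m_2,\dots,m_r)$ for all $\omega\in B'$. Its spaces $E_j$ have bases
depending continuously on $\omega$, formed of functions
$f_{j,1},\dots,f_{j,m_j}$ and, for $j=1$, one more function $f_0$. The norm
$\|f_0\|$ is bounded above and away from $0$, and
\begin{align}
\langle(\Delta-b_j)f_{j,i},f_{j,i'}\rangle&=S_j(\theta)_{ii'}+O(\eps),
\label{conv:old}\\
\langle(\Delta-b_1)f_0,f_0\rangle&=(\lambda-b_1)\|f_0\|^2+O(\eps),
\label{conv:new}\\
\sqrt n\,\langle(\Delta-b_1)f_0,f_{1,i}\rangle&=-c\,u_i
+O\big(\eps^{1/2}+|\lambda-b_1|\,\eps^{-1/2}\big).\label{conv:cross}
\end{align}
\end{theo}

\begin{proof}
We first compare $g$ with $g'$ and continue $\Psi$ to the whole of $Z_n$. We
then build approximate eigenfunctions on $X$, check that they account for all
the eigenvalues up to $\Lambda$, and compute the matrix entries. A prime marks
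objects defined by $g'$. On $X$, unmarked objects refer to $g$.

\medskip\noindent\emph{Step 1: the conformal factor.}
Let $W$ be the union of the $k+1$ seams $\{2\eps\leq y\leq3\eps\}$. The area of
$W$, and that of the discs $\{y\geq\eps\}$ in $Z_n$, are $O(\eps^{-1})$. Use
the coordinates $(y/\eps,t/\eps)$ on $W$. The function $\eta$ has bounded
derivatives in them, and by \eqref{conv:normal} the metrics $g_U$, $g_V$ and
$g'$ differ from $y^{-2}(\de y^2+\de t^2)$ by $O(\eps)$ in $C^2$. So the
curvature $K'$ is $-1+O(\eps)$ on $W$, and it is $-1$ elsewhere. The function
$w$ solves
\begin{equation}\label{conv:liouville}
\Delta'w+e^{2w}-1=-(K'+1).
\end{equation}
The maximum principle gives $\|w\|_\infty=O(\eps)$. Multiplying the equation by
$w$ and integrating gives $\|w\|\leq C\|K'+1\|$. Thus
\begin{equation}\label{conv:w}
\|w\|_\infty=O(\eps),\qquad\|w\|=O(\eps^{1/2}).
\end{equation}
Recall that $\Delta=e^{-2w}\Delta'$ and $\de A=e^{2w}\de A'$. By
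\eqref{conv:normal} and \eqref{conv:w}, the ratio of $g$ to $g_U$ on $U$, and
of $g$ to $g_V$ on $V$, is $1+O(\sqrt\eps)$.

\medskip\noindent\emph{Step 2: the Green potential on the covering.}
This step takes place on $(Z_n,g_\theta)$. Regard $\nu$ as a function supported
near $o_0$. The functions $\phi_i/\sqrt n$ form an orthonormal basis of $E_1$,
so by \eqref{conv:moment} the projection of $\nu$ onto $E_1$ is
$\frac cn\sum u_i\phi_i$. There is therefore a unique function $\Psi_n$ with
\begin{equation}\label{conv:psin}
(\Delta-\lambda)\Psi_n=\nu-\frac cn\sum_iu_i\phi_i,\qquad\Psi_n\perp E_1 .
\end{equation}

Let $\kappa_R$ be a radial cut-off about $o_0$, passing from $1$ to $0$ between
the radii $R$ and $R+1$, where $R$ is large and $R+1<R_n$. As $\Psi$ has order
$s$,
\[
\|(\Delta-\lambda)(\kappa_R\Psi)-\nu\|\leq Ce^{-(s-1/2)R}.
\]
The projections of $\nu$ and $\kappa_R\Psi$ onto $E_1$ have norm at most
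$C_Rn^{-1/2}$. Applying \eqref{conv:gap} to $\Psi_n-\kappa_R\Psi$ gives
\[
\|\Psi_n-\kappa_R\Psi\|\leq Ce^{-(s-1/2)R}+C_Rn^{-1/2}.
\]
Since $\Psi\in L^2(\HH)$, it follows that $\|\Psi_n\|=O(1)$. Letting
$n\to\infty$ and then $R\to\infty$, we also see that $\Psi_n-\Psi\to0$ in $L^2$
on each ball of fixed radius about $o_0$, and that $\Psi_n\to0$ in $L^2$ on
each such ball about $o_1,\dots,o_k$. On these balls, $\Delta-\lambda$ applied
to $\Psi_n-\Psi$, respectively to $\Psi_n$, is $O(1/n)$ in every $C^p$ norm. By
interior elliptic estimates the convergence holds in $C^2$, uniformly
in~$\omega$.

\medskip\noindent\emph{Step 3: approximate eigenfunctions.}
For a function $\phi$ on $Z$, let $\hat\phi=\eta\phi$ on $X$. Suppose that
$\phi$ is a unit eigenfunction of $Z$ with eigenvalue $\mu\leq\Lambda$. Then
$(\Delta'-\mu)\hat\phi$ is bounded and supported in $W$, and
$|(\Delta-\Delta')\hat\phi|\leq C|w|$. Hence
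\begin{equation}\label{conv:phi}
\|(\Delta-\mu)\hat\phi\|=O(\eps^{-1/2}).
\end{equation}
The surgery affects an area $O(\eps^{-1})$ of $Z_n$, so
\begin{equation}\label{conv:gram}
\tfrac1n\langle\hat\phi_{j,i},\hat\phi_{j,i'}\rangle=\delta_{ii'}+O(\eps),
\end{equation}
and the same holds for the scalar product of $g'$.

Next let $\hat\psi=\eta\Psi_n+(1-\eta)\psi$, where $\psi$ is taken to be $0$ on
the copies of $Y$. Its norm is bounded. It is also bounded away from $0$, since
$\hat\psi=\psi$ on the core of $T_\ell$. The support of $\nu$ does not meet $U$
when $\eps$ is small. So \eqref{conv:psin} gives
\begin{equation}\label{conv:seam}
(\Delta'-\lambda)\hat\psi=-\frac cn\sum_iu_i\hat\phi_i+\mathcal E,
\end{equation}
with $\mathcal E$ supported in $W$. We claim that
$\|\mathcal E\|_\infty=O(\eps^{1+s})$. On the seam of $T_\ell$, by
\eqref{conv:match} and Step~2, $\hat\psi-y^s$ tends to $0$ in $C^2$ as
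$n\to\infty$. There $y^s$ is an exact solution for $g_V$, its $C^2$ norm is
$O(\eps^s)$, and $g'-g_V$ is $O(\eps)$ in $C^2$. On the other seams $\hat\psi$
tends to $0$ in $C^2$. This proves the claim.

Put $\mathcal R=(\Delta-\lambda)\hat\psi$. Then
\[
e^{2w}\mathcal R=-\frac cn\sum_iu_i\hat\phi_i+\mathcal E
-\lambda(e^{2w}-1)\hat\psi .
\]
The three terms on the right have norms $O(n^{-1/2})$, $O(\eps^{s+1/2})$ and
$O(\eps)$. Now integrate them against the bounded function $\hat\phi_i$, with
respect to $\de A'$. The first gives $-cu_i+O(\eps)$ by \eqref{conv:gram}. The
second gives $O(\eps^{1+s}\eps^{-1})$. The third gives
$O(\|w\|\,\|\hat\psi\|)$. As $s>\frac12$, we obtain
\begin{equation}\label{conv:R}
\|\mathcal R\|=O(\eps),\qquad
\langle\mathcal R,\hat\phi_i\rangle=-c\,u_i+O(\eps^{1/2}).
\end{equation}

We also need
\begin{equation}\label{conv:orth}
\langle\hat\psi,\hat\phi_i\rangle=O(\eps^{-1/2}).
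\end{equation}
Replacing $\de A$ by $\de A'$ changes this integral by
$O(\|w\|\,\|\hat\psi\|)$. The new integral differs from
$\int_{Z_n}\Psi_n\phi_i=0$ only by integrals over $W$ and over the discs
$\{y\geq2\eps\}$. These sets have area $O(\eps^{-1})$, the function $\phi_i$ is
bounded, and $\hat\psi$ and $\Psi_n$ are bounded in $L^2$. So
\eqref{conv:orth} follows from the Cauchy--Schwarz inequality.

\medskip\noindent\emph{Step 4: counting the eigenvalues.}
Let $F_j$ be the span of the functions $\hat\phi_{j,i}/\sqrt n$, together with
$\hat\psi/\|\hat\psi\|$ if $j=1$. By \eqref{conv:gram} and \eqref{conv:orth},
these functions are orthonormal up to $O(\eps)$. By \eqref{conv:phi} and
\eqref{conv:R}, the operator $\Delta-b_j$ acts on them, up to an error of norm
$O(\eps)$, by the matrix $S_j(\theta)$, or $S_1(\theta)\oplus(\lambda-b_1)$ if
$j=1$. These matrices have norm at most $\sigma'<\sigma$. Therefore
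$\|(\Delta-b_j)f\|<\sigma\|f\|$ for every nonzero $f\in F_j$, and $I_j$
contains at least $\dim F_j$ eigenvalues. Together with $0$, this accounts for
$|\bm|+2$ eigenvalues in $[0,\Lambda]$.

We show by localisation that there are no more. Let $\beta$ be the function
equal to $0$ on $U\setminus V$, to $\frac\pi2$ on $V\setminus U$, and affine in
$\log y$ on the annuli. Then $|\de\beta|=O(|\log\eps|^{-1})$. For $f\in H^1(X)$
put $f_U=f\cos\beta$ and $f_V=f\sin\beta$. We have
\[
\|f\|^2=\|f_U\|^2+\|f_V\|^2,\qquad
\|\de f\|^2=\|\de f_U\|^2+\|\de f_V\|^2-\int_X|\de\beta|^2f^2 .
\]
Extend $f_U$ by zero to $Z_n$, and $f_V$ by zero to the union of $T_\ell$ and
the copies of $Y$. Require that $f_U$ be orthogonal to the first $|\bm|+1$
eigenfunctions of $Z_n$, the constant included, and that $f_V$ be orthogonal to
$\psi$. These are $|\bm|+2$ linear conditions on $f$. Under them, the Rayleigh
quotients of $f_U$ for $g_U$ and of $f_V$ for $g_V$ are at least $\Lambda'$, by
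Lemmas~\ref{conv:cover} and~\ref{conv:torus}. Step~1 then gives
\[
\|\de f\|^2\geq\big(\Lambda'-O(\sqrt\eps)-O(|\log\eps|^{-2})\big)\|f\|^2 .
\]
So $\lambda_{|\bm|+2}(X,g)>\Lambda$ for small $\eps$, and $(X,g)$ has the
stated type.

\medskip\noindent\emph{Step 5: the matrix entries.}
We may now apply \eqref{conv:gap} on $X$. Expanding $\phi_{j,i}$ in
eigenfunctions and using \eqref{conv:phi} and \eqref{conv:R}, we get
\begin{equation}\label{conv:proj}
\|(1-P_j)\hat\phi_{j,i}\|=O(\eps^{-1/2}),\qquad\|(1-P_1)\hat\psi\|=O(\eps).
\end{equation}
Define
\[
f_{j,i}=P_j\hat\phi_{j,i}/\sqrt n,\qquad f_0=P_1\hat\psi .
\]
These functions depend continuously on $\omega$. They differ by $O(\eps)$ from
the almost orthogonal functions of Step~4, so they form bases of the $E_j$, and
$\|f_0\|$ is bounded above and away from $0$. Since $P_j$ commutes with
$\Delta$, formula \eqref{conv:old} follows from \eqref{conv:phi} and
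\eqref{conv:gram}, and formula \eqref{conv:new} follows from \eqref{conv:R}.
Lastly,
\begin{align*}
\sqrt n\,\langle(\Delta-b_1)f_0,f_{1,i}\rangle
&=\langle(\lambda-b_1)\hat\psi+\mathcal R,\,P_1\hat\phi_i\rangle\\
&=(\lambda-b_1)\langle\hat\psi,P_1\hat\phi_i\rangle
+\langle\mathcal R,\hat\phi_i\rangle
-\langle\mathcal R,(1-P_1)\hat\phi_i\rangle .
\end{align*}
By \eqref{conv:orth} and \eqref{conv:proj}, the first term is
$O(|\lambda-b_1|\eps^{-1/2})$. By \eqref{conv:R}, the second is
$-cu_i+O(\eps^{1/2})$. By \eqref{conv:R} and \eqref{conv:proj}, the third is
$O(\eps\cdot\eps^{-1/2})$. This proves \eqref{conv:cross}.
\end{proof}

\section{Prescription of the spectrum}\label{presc}

The surgery perturbs the eigenvalues that have already been placed. To restore
them, the induction must carry a family of metrics rather than a single metric.
We use the following form, in terms of degree, of the transversality hypothesis
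of \cite{cdv88}.

Let $\mathcal S_\bm$ be the direct sum of the spaces of real symmetric matrices
of sizes $m_1,\dots,m_r$. Consider a continuous family $(g_\theta)_{\theta\in
B}$ of hyperbolic metrics of type $\bm$ on a closed connected surface, with $B$
homeomorphic to a closed ball of dimension $\dim\mathcal S_\bm$. Choose bases
of the spaces $E_j$ depending continuously on $\theta$. The matrices of the
quadratic forms $\langle(\Delta-b_j)\cdot,\cdot\rangle$ in these bases define a
continuous map $S:B\to\mathcal S_\bm$.

\begin{definition}
The family is \emph{stable} if $S$ does not vanish on $\partial B$ and has
nonzero degree at $0$. When $\bm=0$, the ball is a point and no condition is
imposed.
\end{definition}

This does not depend on the bases, which need not be orthonormal. Indeed, two
choices differ by a map from $B$ to a product of linear groups, and such a map
is homotopic to a constant. A stable family contains a metric with
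$S(\theta)=0$. The spectrum of that metric in $(0,\Lambda]$ consists exactly of
the numbers $b_j$, with multiplicities $m_j$.

\begin{lem}\label{presc:step}
Suppose that some closed orientable surface $Z$ carries a stable family of
type~$\bm$. Let $\bm'$ be obtained by adding $1$ to one entry of $\bm$. Then
every closed connected surface of sufficiently negative Euler characteristic
carries a stable family of type $\bm'$.
\end{lem}

\begin{proof}
After relabelling the $b_j$, we may assume that the entry is the first. Apply
Theorem~\ref{conv:th}. It gives a family of type $\bm'$ parametrised by
$B'=B\times J\times D$, which is a ball of dimension
\[
\dim\mathcal S_\bm+1+m_1=\dim\mathcal S_{\bm'} .
\]
Let $\Phi:B'\to\mathcal S_\bm\times\R\times\R^{m_1}$ be the map whose
components are the left-hand sides of \eqref{conv:old}, \eqref{conv:new} and
\eqref{conv:cross}. It differs from the map $S$ of the new family by a linear
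isomorphism of the target, so it is enough to compute its degree. Compare it
with
\[
\Phi_0(\theta,\ell,u)=\big(S(\theta),\ (\lambda(\ell)-b_1)\|f_0\|^2,\ -c\,u\big),
\]
where $S(\theta)=(S_1(\theta),\dots,S_r(\theta))$ belongs to the given family.

Suppose that a convex combination of $\Phi$ and $\Phi_0$ vanishes at $\omega$.
By \eqref{conv:old}, $S(\theta)=O(\eps)$. By \eqref{conv:new},
$\lambda(\ell)-b_1=O(\eps)$. Inserting this in \eqref{conv:cross} gives
$u=O(\eps^{1/2})$. On the other hand, $|S|$ is bounded away from $0$ on
$\partial B$, the number $|\lambda-b_1|$ equals $\frac\sigma2$ on $\partial J$,
and the radius of $D$ is fixed. So for small $\eps$ the point $\omega$ is not
on $\partial B'$. Hence $\Phi$ does not vanish on $\partial B'$ and has the
same degree as $\Phi_0$.

Deform the positive factors $\|f_0\|^2$ and $c$ to $1$. This creates no zero on
the boundary and turns $\Phi_0$ into the product map
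$(S(\theta),\lambda(\ell)-b_1,-u)$. By \eqref{conv:J}, the middle factor has
degree $1$. The degree of $\Phi$ is therefore that of $S$ up to sign, and is
not zero. Factors of dimension zero are simply omitted from this argument. The
new family is thus stable.

It remains to see which surfaces occur. If $Y$ is a torus with a funnel, $X$ is
orientable and $\chi(X)=n\chi(Z)-2-2k$. If $Y$ is the Möbius band and $k\geq1$,
then $X$ is not orientable and $\chi(X)=n\chi(Z)-2-k$. Let $k$ run from $1$ to
$|\chi(Z)|$. These are finitely many choices, and for each of them all large
$n$ are allowed. We obtain every closed surface of sufficiently negative Euler
characteristic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:th}]
Let $b_1,\dots,b_r$ be the distinct values taken by $a_1,\dots,a_N$, and let
$m_j$ be the number of times $b_j$ occurs. By \cite{hm23} there is a closed
orientable hyperbolic surface with $\lambda_1>\Lambda$. It is a stable family
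of type $0$. Apply Lemma~\ref{presc:step} $N$ times, choosing an orientable
surface at each stage but the last. We obtain a stable family of type
$(m_1,\dots,m_r)$ on every closed connected surface of sufficiently negative
Euler characteristic. A zero of the associated map $S$ is a hyperbolic metric
whose spectrum in $(0,\Lambda]$ is $a_1,\dots,a_N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:cor}]
Cheng's comparison theorem \cite{ch75} bounds $\lambda_N$ by the first
Dirichlet eigenvalue of a ball of $\HH$ of radius $\operatorname{diam}/(2N)$.
The diameter tends to infinity with the genus, so
$\lambda_N\leq\frac14+o(1)$. Conversely, Theorem~\ref{intro:th} realises a
dense subset of the stated region, each point in every large genus. This proves
the first assertion.

If $0<a<\frac14$, apply the theorem to a constant sequence. If $a>\frac14$, the
equality $\lambda_1=a$ bounds the genus $\gamma$ by what we have just seen, and
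the multiplicity of $\lambda_1$ is at most $4\gamma+3$ \cite{be80}. This proves
the second assertion.

For the third, take an orientable surface given by the theorem and a number
$L>0$. Let $\gamma_1,\dots,\gamma_p$ represent its unoriented primitive closed
geodesics of length at most $L$. By \cite{pz24}, the numbers of cycles of given
lengths of the random permutations $\alpha_n(\gamma_i)$ converge jointly to
independent Poisson variables. So, with probability bounded away from $0$, the
covering defined by $\alpha_n$ has no closed geodesic of length at most $L$. By
Theorem~\ref{conv:random}(a), with probability tending to $1$ it is connected
and has the same spectrum in $[0,\Lambda]$ as its base. For large $n$, some
covering has both properties.
\end{proof}

\end{document}
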